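\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,algorithm,algorithmic,hyperref}

\newcommand{\rdd}{\mathbb{R}^{d}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{{\rm D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\DeclarePairedDelimiter\ip{\langle}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Robust mean estimation with unknown covariance under concentrated differential privacy from nearly linearly many samples}
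\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time estimator of a $d$-dimensional mean that satisfies $\rho$-zero-concentrated differential privacy, is not given the covariance, and is accurate in Mahalanobis norm once the sample size is nearly linear in $d$. Earlier efficient estimators with this privacy guarantee needed about $d^{3/2}$ samples, even for Gaussian data. For centrally symmetric distributions with two moments and a mild spread condition, the error under $\eta$-contamination is $\tO(\sqrt{d/n}+d/(n\sqrt\rho)+\eta\sqrt d)$. The first two terms are minimax optimal up to logarithmic factors, and so are our rates for asymmetric heavy-tailed distributions. The estimator clips the data to a zonotope that is built from the data and never released. The same construction gives private linear regression from nearly linearly many samples, with polylogarithmic dependence on the condition number.
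\end{abstract}

\section{Introduction}
The sample mean of $n$ observations in $\rdd$ has error about $\sqrt{d/n}$ in the Mahalanobis norm of the population, and it needs no knowledge of the covariance $\Sigma$ to achieve this. A private estimator must add noise, and to keep this guarantee the noise has to follow the shape of $\Sigma$. One can estimate $\Sigma$ privately first, but that takes about $d^{3/2}$ samples \citep{KMS22,Nar23}, far more than the mean itself requires.

Under \emph{approximate} differential privacy, this cost can be avoided in polynomial time \citep{BHS23,DHK23}. Under the stronger notion of zero-concentrated differential privacy (zCDP), no efficient way of avoiding it was known, to our knowledge. The recent balloon mean of \citet{Ram26} satisfies zCDP and tolerates heavy tails and outliers. Its guarantees, however, assume that $\Sigma$ is known, and removing this assumption is the first open direction listed there.

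We show that the covariance need not be known or privately learned. Our estimator, the \emph{zonotope mean}, satisfies zCDP, runs in polynomial time, and reaches constant Mahalanobis error from $\tO(d/\sqrt\rho)$ samples. It does so under heavy tails, without elliptical structure, and with a fraction of order $1/\sqrt d$ of the sample replaced by an adversary.

Like the balloon mean, the zonotope mean alternates between clipping the data to a ``balloon'' and taking a noisy average. There are two differences. First, the balloon is not an ellipsoid. It is a zonotope, a sum of line segments, with one segment for each clipped observation. Replacing one observation changes the sample covariance by a relative amount $d/n$, but changes this zonotope by only about $\sqrt d/n$. Second, the balloon is never released. It affects the output only through the clipped averages and the shape of their noise, and we construct a noise law that hides small changes of shape at every R\'enyi order.

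\subsection{Related work}
Under zCDP, \citet{KLSU19} and \citet{BDKU20} handle an unknown covariance by estimating it privately, which leads to a sample size of order $d^{3/2}$. \citet{KSU20} treat heavy tails, with error measured in the Euclidean norm. Pure differential privacy implies zCDP, and the efficient pure methods of \citet{HKMN23} and \citet{ABMT25} for unknown covariance use about $d^2$ samples.

The closest results are for approximate privacy. \citet{BGSUZ21} and \citet{LKO22} showed that nearly linearly many samples suffice in exponential time. \citet{BHS23} and \citet{DHK23} achieved this in polynomial time, and \citet{ISSP24} extended the approach to least squares. We take from this line of work the idea of shaping the noise by a stable summary of the data that is not itself private. The efficient algorithms test whether the data are well behaved and then add Gaussian noise with a data-dependent covariance. Neither step satisfies zCDP. The test lets a bad dataset through with positive probability, and two Gaussians with different covariances have infinite R\'enyi divergence, in one direction or the other, at all large orders.

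Several other ideas have earlier sources. Iterated clipping is used by \citet{BDKU20} and \citet{Ram26}. Zonoids of samples were studied by \citet{KM97}, and our multiplicative analysis of clipping weights resembles the analysis of Lewis weights by \citet{CP15}. Noise drawn from a convex body is due to \citet{HT10}. In one dimension, \citet{BS19} obtain zCDP with a data-dependent scale by using heavy-tailed noise. \citet{GLL22} and \citet{GLLST23} prove privacy for densities $e^{-\Psi}$ when $\Psi$ is strongly convex and changes by a Lipschitz function. Our Lemma~\ref{lem:noise} is a counterpart for the Legendre transform of $\Psi$, and it uses the Pr\'ekopa--Leindler inequality in the manner of \citet{Mau91} and \citet{BL00}.

\subsection{Contributions}
\begin{itemize}
\item We give a polynomial-time $\rho$-zCDP estimator that attains Mahalanobis error $\varepsilon$ from $\tO(d/\varepsilon^2+d/(\varepsilon\sqrt\rho))$ samples when the covariance is unknown. This holds for Gaussian data and for symmetric data with only two moments, under the spread condition of Section~\ref{sec:problem}. It lowers the dependence on the dimension from $d^{3/2}$ to $d$ and is optimal up to logarithmic factors.
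\item Without symmetry, the same estimator is optimal up to logarithmic factors under $k$ bounded moments, for every $k\ge2$. At constant accuracy it tolerates adversarial contamination of order $1/\sqrt d$. Known computational lower bounds indicate that this is the limit for efficient methods with $\tO(d)$ samples, even without privacy.
\item We give the corresponding result for linear regression with an unknown Gaussian design.
\end{itemize}

\section{Background}
\subsection{Problem}\label{sec:problem}
Write $|x|$ for the Euclidean norm, $B$ for its unit ball, and $|x|_\Sigma=|\Sigma^{-1/2}x|$. The symbols $c,C$, and the constants implicit in $\lesssim$, are universal unless we say otherwise. The goal is to estimate $\mu$ in the norm $|\cdot|_\Sigma$ in the following model, where neither $\mu$ nor $\Sigma$ is known.

\begin{condition}\label{cond:model}
The vectors $X_1,\dots,X_n$ are independent copies of $X\in\rdd$, which has mean $\mu$ and covariance $\Sigma$. Put $Y=\Sigma^{-1/2}(X-\mu)$.
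\begin{enumerate}[label=(\alph*)]
\item For a known $R\ge1$, we have $|\mu|\le R$ and $I\preceq\Sigma\preceq R^2I$.
\item For some $A\ge1$, we have $\E|\ip{v,Y}|\ge1/A$ for every unit vector $v$.
\item We observe $X_1',\dots,X_n'$. At most $\eta n$ of these differ from the original points, and the replacements may depend on the whole sample.
\end{enumerate}
\end{condition}

Some prior bounds as in (a) are unavoidable under zCDP \citep{BS16}. Our results depend on $R$ only through $\log R$, so the condition number of $\Sigma$ may be very large.

Part (b) says that no direction gets nearly all of its variance from a rare event. It holds with $A=\sqrt{\pi/2}$ for Gaussians and with $A=\pi/2$ for the multivariate $t_3$ law. It holds with $A=\sqrt{\pi d/2}/\E|Y|$ for any elliptical law. By H\"older's inequality, it also holds with $A=Q^{k/(k-2)}$ whenever $k>2$ and
\begin{equation}\label{eq:moment}
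\E|\ip{v,Y}|^k\le Q^k\quad\text{for all unit }v.
\end{equation}
We call $X$ \emph{symmetric} if $Y$ and $-Y$ have the same law. Without symmetry, the bias from clipping is governed by
\[
b(r)=\sup_{|v|=1}\E\big[|\ip{v,Y}|\ind{|Y|>r}\big].
\]
Under \eqref{eq:moment} with $k\ge2$, Minkowski's inequality gives $\E|Y|^k\le(Q\sqrt d)^k$. The inequalities of H\"older and Markov then give
\begin{equation}\label{eq:tail}
b(r)\le Q\,(Q\sqrt d/r)^{k-1}.
\end{equation}
In particular $b(r)\le\sqrt d/r$ always, because \eqref{eq:moment} holds with $k=2$ and $Q=1$.

\subsection{Differential privacy}
Two datasets of size $n$ are adjacent if they differ in one entry. For densities $P'$ and $P$, the R\'enyi divergence of order $\alpha>1$ is $\D_\alpha(P'|P)=(\alpha-1)^{-1}\log\int (P')^{\alpha}P^{1-\alpha}$.

\begin{definition}[\citealp{BS16}]
An algorithm is $\rho$-zCDP if its output laws $P,P'$ on any two adjacent datasets satisfy $\D_\alpha(P'|P)\le\alpha\rho$ for all $\alpha>1$.
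\end{definition}

We use the following standard properties; see \citet{BS16}. The divergence is nondecreasing in $\alpha$ and is at most $\D_\infty(P'|P)=\sup\log(P'/P)$. It does not increase under post-processing. A common bound on $\D_\alpha(P'_t|P_t)$ is inherited by mixtures over $t$ with the same mixing law. Finally, suppose that an algorithm releases $M$ values in turn, and that each has conditional divergence at most $\alpha\rho_0$ for every fixed value of the earlier ones. Then the whole sequence is $M\rho_0$-zCDP.

\section{Algorithm description}\label{sec:alg}
A list $G=(g_j)$ of vectors spanning $\rdd$ generates the zonotope $K=\sum_j[-g_j,g_j]$. Its support function and its gauge are
\[
h(v)=\sum_j|\ip{v,g_j}|\qquad\text{and}\qquad\|z\|_K=\min\{t\ge0:z\in tK\}.
\]
To see why this body is useful, take $g_i=Y_i/n$ for a whitened sample. Condition~\ref{cond:model}(b) makes $K$ comparable to $B$. A typical $Y_i$ has length $\sqrt d$, so its own segment lies in a multiple of $K$ of order $\sqrt d/n$. Clipping will enforce such a bound on every dataset.

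The inputs are the budget $\rho\in(0,1]$, the failure probability $\delta\in(0,1)$, the bound $R$, and a clipping level $L\ge1$, typically a multiple of $\sqrt d$. From these we set
\begin{equation}\label{eq:params}
\begin{gathered}
M=\lceil5\log(nR)\rceil,\qquad \ell=\log(20M/\delta),\qquad \bar d=d+\ell,\qquad \gamma=1/\log(d+nM),\\
s=\frac{3LM}{n},\qquad \kappa=\sqrt{\frac{\gamma\rho}{72M\bar d}},\qquad\sigma=\frac{45s}{\kappa}.
\end{gathered}
\end{equation}
Here $M$ is the number of iterations, $s$ bounds the relative effect of one observation on the balloon, and $\sigma$ is the size of the noise relative to the balloon. We always assume $n\ge2$, so that $\gamma<1$.

The noise uses a rounded version of $K$. With $p=1+\gamma$, define the norm
\[
\|v\|=\Big(\sum_j|\ip{v,g_j}|^p\Big)^{1/p},
\]
and let $\|\cdot\|_*$ be its dual norm. Our lists have at most $d+nM$ entries, so H\"older's inequality gives
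\begin{equation}\label{eq:norms}
\|v\|\le h(v)\le e\|v\|,\qquad\text{and hence}\qquad\|z\|_K\le\|z\|_*.
\end{equation}
The \emph{noise associated with} $\|\cdot\|$ is $\xi=SW$, where $S$ and $W$ are independent, $W$ has density proportional to $\exp(-\|w\|_*^2/2)$, and $\Pr(S>t)=t^{-\bar d}$ for $t\ge1$. The random scale $S$ is usually close to $1$. Its purpose is to control the divergences of very high order.

\begin{algorithm}[t]
\caption{ZonotopeMean}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE Data $x_1,\dots,x_n$; parameters $\rho,\delta,R,L$ for which $\sigma\le1/100$
\STATE $\tilde\mu_0\gets0$, and $G_0\gets$ the standard basis of $\rdd$ multiplied by $R$
\FOR{$m=1,\dots,M$}
\STATE For each $i$, deterministically compute $t_i$ between $\|x_i-\tilde\mu_{m-1}\|_{K_{m-1}}$ and $e^{1/n}$ times this value\label{ln:gauge}
\STATE $w_{m,i}\gets L/\max(L,t_i)$, and $y_{m,i}\gets w_{m,i}(x_i-\tilde\mu_{m-1})$
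\STATE $G_m\gets$ the list $G_{m-1}$ with every vector halved, followed by $y_{m,1}/n,\dots,y_{m,n}/n$\label{ln:balloon}
\STATE Draw the noise $\xi_m$ associated with the norm of $G_m$
\STATE $\tilde\mu_m\gets\tilde\mu_{m-1}+n^{-1}\sum_iy_{m,i}+\sigma\xi_m/(5\sqrt{\bar d})$
\ENDFOR
\STATE $\Gamma\gets(n^2R)^{-1}\mathbb Z^d\cap[-3R,3R]^d$
\RETURN $\tilde\mu$, a uniform point of $\Gamma$ with probability $\delta/4$, and otherwise the point of $\Gamma$ nearest to $\tilde\mu_M$
\end{algorithmic}
\end{algorithm}

The procedure is Algorithm~\ref{alg:main}. There and below, $K_m$ is the zonotope of $G_m$ and $h_m$ is its support function. By construction,
\begin{equation}\label{eq:update}
y_{m,i}\in LK_{m-1}\qquad\text{and}\qquad h_m(v)=\frac12h_{m-1}(v)+\frac1n\sum_{i=1}^n|\ip{v,y_{m,i}}|.
\end{equation}
The balloon thus starts as a large cube and deflates until the clipped data hold it up. The final line allows us to use an approximate sampler for $\xi_m$ and still have exact zCDP.

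\section{Theory}
We begin with privacy and running time. Time is counted in operations on real numbers, including powers and draws of scalar random variables.

\begin{proposition}\label{prop:privacy}
If $\sigma\le1/100$, then Algorithm~\ref{alg:main} has an implementation that is $\rho$-zCDP on all datasets and runs in time polynomial in $n$, $d$ and $\log(R/\delta)$.
\end{proposition}

For accuracy, the clipping level must be large enough to leave typical points alone, and small enough that outliers cannot hold the balloon up.

\begin{condition}\label{cond:tuning}
For a sufficiently large universal constant $C_0$,
\[
L\ge C_0A^2\sqrt d,\qquad n\ge C_0A^2d\ell,\qquad(\eta+\ell/n)L\le1/C_0,\qquad\sigma\le1/100.
\]
\end{condition}

\begin{theorem}\label{thm:main}
Under Conditions~\ref{cond:model} and~\ref{cond:tuning}, with probability at least $1-\delta$,
\[
|\tilde\mu-\mu|_\Sigma\lesssim\sqrt{\frac{d\ell}n}+\frac Ln\sqrt{\frac{M^3\bar d}{\gamma\rho}}+\Big(\eta+\frac\ell n\Big)L+b\Big(\frac L{8A}\Big).
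\]
If $X$ is symmetric, the last term can be omitted.
\end{theorem}

The proofs are in Appendix~\ref{app:proofs}. Taking $L=C_0A^2\sqrt d$ in the symmetric case, and $L$ of order $\sqrt d\,\varepsilon^{-1/(k-1)}$ together with \eqref{eq:tail} in general, gives the following. Here $\tO$ hides powers of $\log(2dR/(\varepsilon\delta\rho))$, and constants may depend on $A$, $Q$ and $k$.

\begin{corollary}\label{cor:samples}
Assume Condition~\ref{cond:model} and let $\varepsilon\in(0,1)$. A polynomial-time $\rho$-zCDP estimator achieves $|\tilde\mu-\mu|_\Sigma\le\varepsilon$ with probability $1-\delta$ in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $X$ is symmetric, $\eta\le c\varepsilon/\sqrt d$, and the sample size is $\displaystyle\tO\Big(\frac d{\varepsilon^2}+\frac d{\varepsilon\sqrt\rho}\Big)$.
\item $X$ satisfies \eqref{eq:moment} for some $k\ge2$, $\eta\le c\varepsilon^{k/(k-1)}/\sqrt d$, and the sample size is $\displaystyle\tO\Big(\frac d{\varepsilon^2}+\frac d{\varepsilon^{k/(k-1)}\sqrt\rho}\Big)$.
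\end{enumerate}
\end{corollary}

Both sample sizes are optimal up to logarithmic factors, even for $\eta=0$ and unlimited computation, once $R$ is a sufficiently large polynomial in $d$. Indeed, zCDP implies approximate privacy with parameter $\sqrt\rho$ up to a logarithmic factor. Case (a) therefore matches the lower bound of \citet{KLSU19} for Gaussians with \emph{known} covariance. Case (b) matches the lower bound of \citet{Nar23} for Euclidean error under $k$ bounded moments. To place the latter instances in our model, add an independent $\cN(0,I)$ vector to each observation. This gives $I\preceq\Sigma\preceq2I$ and, by Jensen's inequality, a constant $A$.

For elliptical data with known covariance, \citet{Ram26} obtains an error of $\sqrt{d/(n\rho)}+\sqrt{d\eta}$, up to logarithmic factors. For constant $A$, Theorem~\ref{thm:main} gives $\sqrt{d/n}+d/(n\sqrt\rho)+\eta\sqrt d$ without knowledge of the covariance. The earlier bound is below $1$ only when $\eta<1/d$, and in that range $\eta\sqrt d\le\sqrt\eta$.

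\begin{remark}[Contamination]
Our contamination term is not dimension-free, and we need $\eta\lesssim1/\sqrt d$. There is evidence that this threshold cannot be raised at our sample size. \citet{DHPT25} prove low-degree and statistical query lower bounds of $\widetilde\Omega(\eta^2d^2)$ samples for a testing version of this problem, with Gaussian data, constant accuracy and no privacy. For $n=\tO(d)$, this leaves only $\eta=\tO(1/\sqrt d)$.
\end{remark}

The hidden balloon can also stand in for a preconditioner in regression. In the next result, the data are $n$ independent copies of $(X,\ip{\beta,X}+\varsigma\zeta)$, of which an adversary replaces at most $\eta n$. Here $X\sim\cN(0,\Sigma)$ and $\zeta\sim\cN(0,1)$ are independent. All that is known about the parameters is that $|\beta|\le R$, $I\preceq\Sigma\preceq R^2I$ and $1\le\varsigma\le R$.

\begin{theorem}\label{thm:reg}
There are a universal constant $C$ and a polynomial-time $\rho$-zCDP estimator $\tilde\beta$ with the following property. If
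\[
\varepsilon:=\log^{C}(10ndR/\delta)\Big(\sqrt{\frac dn}+\frac d{n\sqrt\rho}+\eta\sqrt d\Big)\le1,
\]
then $|\Sigma^{1/2}(\tilde\beta-\beta)|\le\varsigma\varepsilon$ with probability at least $1-\delta$.
\end{theorem}

\section{Summary of results and future directions}
Under zCDP, not knowing the covariance costs only logarithmic factors in the sample size for mean estimation, and this can be achieved in polynomial time. The result covers heavy-tailed distributions that need not be elliptical, and it allows adversarial outliers.

There are three main limitations. First, the algorithm solves many linear programs and samples from convex bodies. It is much slower than the balloon mean, and we have neither optimized its constants nor tested it empirically. Second, we have not determined the best powers of $\log R$ and $\log(1/\delta)$. Third, extra samples do not improve our contamination term. It would be interesting to obtain dimension-free error under zCDP from about $d+\eta^2d^2$ samples, which would match the non-private tradeoff of \citet{DHPT25}.

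\appendix
\section{Technical proofs}\label{app:proofs}

\paragraph{Overview of proof strategy:} Accuracy and privacy have separate proofs. For accuracy, we build a reference balloon and a reference mean from the uncorrupted sample (Lemmas~\ref{lem:sample} and~\ref{lem:reference}). We show that the actual balloon never collapses (Lemma~\ref{lem:invariant}), and that the balloon and the center jointly approach the reference at a geometric rate (Lemma~\ref{lem:contraction}). For privacy, we show that replacing an observation changes the \emph{gradient} of the squared norm by a relative amount $O(s)$ (Lemma~\ref{lem:stable}). Such a change costs only $O(s^2\bar d/\gamma)$ in zCDP (Lemma~\ref{lem:noise}). Since $s$ is about $\sqrt d/n$, this cost is about $d^2/n^2$, which explains the sample size.

\paragraph{Notation for the accuracy proof:} Gauges, zonotopes and clipping commute with linear maps. We may therefore work in the coordinates $x\mapsto\Sigma^{-1/2}(x-\mu)$, and we write $\theta_m$ for $\tilde\mu_m$ in these coordinates. Condition~\ref{cond:model}(a) gives
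\begin{equation}\label{eq:init}
B\subset K_0\subset R\sqrt d\,B,\qquad\theta_0\in K_0,\qquad|\theta_0|\le R.
\end{equation}
Set
\[
a=1/A,\qquad r=aL/8,\qquad\eta'=\eta+4\ell/n,\qquad\epsilon_n=C\sqrt{d\ell/n},\qquad\hat b=b(r)+\epsilon_n.
\]
Let $Y_i=\Sigma^{-1/2}(X_i-\mu)$ and $Z_i=Y_i\ind{|Y_i|\le\sqrt{nd/\ell}}$. Call an index \emph{central} if $|Z_i|\le r$, and let $f$ be the fraction of indices that are not central. Let $U$ be the set of indices whose observed point equals $Z_i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The variable $\|W\|_*$ has the $\chi_d$ distribution. Hence, except with probability $2e^{-\ell}$,
\[
\|\xi_m\|_*\le e(\sqrt d+\sqrt{2\ell})\le5\sqrt{\bar d}.
\]
By \eqref{eq:norms}, except with probability $2Me^{-\ell}$,
\begin{equation}\label{eq:noise-size}
\text{the noise added in iteration $m$ lies in $\sigma K_m$, for every $m$.}
\end{equation}
Assume this, and assume the conclusions of Lemmas~\ref{lem:sample} and~\ref{lem:reference}, which fail with probability at most $6e^{-\ell}$. Let $\cE_m$ and $\Xi$ be as in Lemma~\ref{lem:contraction}.

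By \eqref{eq:init}, $\cE_0\le9R\sqrt d$, and $(2/3)^M\le(nR)^{-2}$. Iterating Lemma~\ref{lem:contraction} gives
\[
4|\theta_M|\le\cE_M\le9/n+123\,\Xi,\qquad\text{so}\qquad|\theta_M|\le33\,\Xi.
\]
Lemma~\ref{lem:reference} and \eqref{eq:params} bound $\Xi$ by a constant times the claimed rate.

By \eqref{eq:small} below, $33\,\Xi\le2$. So $\tilde\mu_M\in[-3R,3R]^d$, and rounding to $\Gamma$ adds at most $1/n$ to the error. The uniform output has probability $\delta/4$, and the approximate sampler of Section~\ref{sec:privacy} changes any probability by at most $\delta/100$. The total failure probability is below $\delta$.
\end{proof}

\subsection{Regularity of the sample and the reference balloon}
\begin{lemma}\label{lem:sample}
Under Conditions~\ref{cond:model} and~\ref{cond:tuning}, with probability at least $1-5e^{-\ell}$ the following hold for all unit vectors $v$:
\begin{enumerate}[label=(\roman*)]
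\item $|U|\ge(1-\eta')n$;
\item $n^{-1}\sum_i|Z_i|^2\le Cd$;
\item $|n^{-1}\sum_iZ_i|\le\epsilon_n$;
\item $a-\epsilon_n\le n^{-1}\sum_i|\ip{v,Z_i}|\le1+\epsilon_n$;
\item $n^{-1}\sum_i|\ip{v,Z_i}|\ind{|Z_i|>r}\le\hat b$.
\end{enumerate}
On this event,
\begin{equation}\label{eq:small}
\max\{\epsilon_n/a,\ \hat b/a,\ f,\ \eta'L\}\le1/200.
\end{equation}
\end{lemma}
\begin{proof}
Let $T=\sqrt{nd/\ell}$. The number of indices with $|Y_i|>T$ is binomial with mean at most $\ell$. It exceeds $4\ell$ with probability at most $e^{-\ell}$, which gives (i). The variables $|Z_i|^2$ are bounded by $T^2$, with mean at most $d$ and variance at most $T^2d$. Bernstein's inequality gives (ii).

Each of (iii)--(v) concerns a class of functions $\phi(\ip{v,Z_i'})$, where $\phi$ is the identity or the absolute value, and $Z_i'$ is $Z_i$ or $Z_i\ind{|Z_i|>r}$. These functions are bounded by $T$ and have second moment at most $1$. By symmetrization and contraction, the expected uniform deviation is at most $4\sqrt{d/n}$. By Lemma~\ref{lem:talagrand}, the uniform deviation is $\lesssim\sqrt{d\ell/n}$ except with probability $e^{-\ell}$. Replacing $Y_i$ by $Z_i$ changes the expectations by at most $b(T)\le\sqrt{\ell/n}$. This proves (iii)--(v).

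Finally, $b(r)\le\sqrt d/r\le8a/C_0$, and (ii) gives $f\le Cd/r^2$. So \eqref{eq:small} follows from Condition~\ref{cond:tuning}.
\end{proof}

\begin{lemma}\label{lem:reference}
On the event of Lemma~\ref{lem:sample}, there is a symmetric convex body $K^\circ$ with $aB\subset K^\circ\subset4B$ whose support function satisfies
\[
h^\circ(v)=\frac12h^\circ(v)+\frac1n\sum_i|\ip{v,y_i^\circ}|,\qquad\text{where }\ y_i^\circ=w_i^\circ Z_i,\quad w_i^\circ=\frac L{\max(L,\|Z_i\|_{K^\circ})}.
\]
The vector $\theta^\circ=n^{-1}\sum_iy_i^\circ$ satisfies $|\theta^\circ|\le\epsilon_n+\hat b$. If $X$ is symmetric, then also $|\theta^\circ|\lesssim\sqrt{d\ell/n}$, outside a further event of probability $e^{-\ell}$.
\end{lemma}
\begin{proof}
Let $\Phi(K)$ be the zonotope generated by the vectors $(2/n)LZ_i/\max(L,\|Z_i\|_K)$. The map $\Phi$ preserves inclusion. By (iv), $\Phi(K)\subset4B$. If $K\supset aB$, then central points have weight $1$, so (iv) and (v) give $\Phi(K)\supset2(a-\epsilon_n-\hat b)B\supset aB$. The iterates of $\Phi$ starting from $4B$ therefore decrease to a body $K^\circ\supset aB$, which is a fixed point by continuity. Since $w_i^\circ=1$ at central indices, (iii) and (v) give $|\theta^\circ|\le\epsilon_n+\hat b$.

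Now let $X$ be symmetric. Properties (ii), (iv) and (v), the body $K^\circ$, and the weights $w_i^\circ$ are unchanged if any $Z_i$ is replaced by $-Z_i$. Given the pairs $\{Z_i,-Z_i\}$, the vector $\theta^\circ$ is therefore a sum of fixed vectors with independent random signs. By (ii), their squared lengths add up to at most $Cd/n$. Thus $\E|\theta^\circ|\le\sqrt{Cd/n}$ conditionally, and the bounded differences inequality completes the proof.
\end{proof}

\subsection{Contraction in a single iteration}
In this subsection we assume \eqref{eq:noise-size} and the event of Lemma~\ref{lem:sample}. Within iteration $m$ we write $w_i=w_{m,i}$ and $y_i=y_{m,i}$. Put $\hat y_i=w_iZ_i$ for $i\in U$, and $\hat y_i=y_i$ otherwise. Since $y_i=\hat y_i-w_i\theta_{m-1}$ for $i\in U$, the update reads
\begin{equation}\label{eq:center}
\theta_m=(1-\bar w)\theta_{m-1}+\frac1n\sum_i\hat y_i+\text{noise},\qquad\text{where }\ \bar w=\frac1n\sum_{i\in U}w_i.
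\end{equation}

\begin{lemma}\label{lem:invariant}
For every $m$, we have $K_m\supset(a/2)B$ and $\theta_m\in K_m$. In every iteration, $w_i=1$ for all central $i\in U$, and so $0\le1-\bar w\le1/100$.
\end{lemma}
\begin{proof}
The two inclusions hold for $m=0$ by \eqref{eq:init}. Assume them for $m-1$, and let $I$ be the set of central indices in $U$. For $i\in I$,
\[
\|Z_i-\theta_{m-1}\|_{K_{m-1}}\le2r/a+1\le L/2,
\]
so $w_i=1$. Hence $1-\bar w\le f+\eta'\le1/100$.

Let $\epsilon'=\epsilon_n+\hat b+\eta'r$, which is at most $a/90$ by \eqref{eq:small}. By (i) and (iii)--(v), for every unit vector $v$,
\[
\frac1n\sum_{i\in I}|\ip{v,Z_i}|\ge a-\epsilon',\qquad\Big|\frac1n\sum_{i\in I}Z_i\Big|\le\epsilon',\qquad\Big|\frac1n\sum_{i\in U}w_iZ_i\Big|\le\epsilon'.
\]
Put $u=\ip{v,\theta_{m-1}}$ and $J=n^{-1}\sum_{i\in I}|\ip{v,Z_i}-u|$. The first bound gives $J\ge a-\epsilon'-|u|$, and the second gives $J\ge|u|/2-\epsilon'$. Thus $3J\ge a-3\epsilon'$, so $J\ge a/4$. By \eqref{eq:update}, $h_m(v)\ge a/4+J\ge a/2$.

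Finally, $K_{m-1}\subset2K_m$, and $y_i\in LK_{m-1}$ for all $i$. So \eqref{eq:center} gives
\[
\|\theta_m\|_{K_m}\le2(1-\bar w)+2\epsilon'/a+2\eta'L+\sigma\le1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:contraction}
Let $H_m=\sup_{|v|=1}|h_m(v)-h^\circ(v)|$, $\cE_m=H_m+4|\theta_m|$, and $\Xi=|\theta^\circ|+\eta'L+\sigma+1/n$. Then
\[
\cE_m\le\tfrac23\,\cE_{m-1}+41\,\Xi.
\]
\end{lemma}
\begin{proof}
Abbreviate $H=H_{m-1}$, $K=K_{m-1}$ and $\theta=\theta_{m-1}$. We first compare $w_i$ with $w_i^\circ$ for $i\in U$. Both equal $1$ if $i$ is central. In general,
\[
|w_i-w_i^\circ|\le\big|\log\max(L,t_i)-\log\max(L,\|Z_i\|_{K^\circ})\big|.
\]
We bound the right side in three steps. Replacing $t_i$ by $\|Z_i-\theta\|_K$ costs at most $1/n$. Replacing this by $\|Z_i\|_K$ costs at most $\|\theta\|_K/L\le2|\theta|/(aL)\le|\theta|$. Both $K$ and $K^\circ$ contain $(a/2)B$, so each lies in $1+2H/a$ times the other, and passing from $K$ to $K^\circ$ costs at most $2H/a$.

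For $i\notin U$, we use $y_i\in LK\subset L(4+H)B$ and $y_i^\circ\in4LB$. With (v) and \eqref{eq:small}, we obtain for every unit vector $v$ that
\begin{align*}
\frac1n\sum_i|\ip{v,\hat y_i-y_i^\circ}|&\le\hat b\,(2H/a+|\theta|+1/n)+\eta'L(8+H)\\
&\le0.02H+0.01|\theta|+8(\eta'L+1/n).
\end{align*}
Subtract the fixed point equation for $h^\circ$ from \eqref{eq:update}, and use $|y_i-\hat y_i|\le|\theta|$. This gives
\[
H_m\le0.52H+1.01|\theta|+8\,\Xi.
\]
In \eqref{eq:center}, the noise has length at most $\sigma(4+H_m)$. Therefore
\[
|\theta_m|\le0.02H+0.02|\theta|+0.01H_m+8\,\Xi.
\]
Together these give $\cE_m\le0.63H+1.14|\theta|+41\,\Xi$, which implies the claim.
\end{proof}

\subsection{Stability of the balloon}
We now return to the original coordinates and to arbitrary datasets. Let $\psi(t)=|t|^{p-1}\operatorname{sign}(t)$. For the norm of a list $G$, the function $\Psi(v)=\|v\|^2/2$ is continuously differentiable, with
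\begin{equation}\label{eq:grad}
\ip{\nabla\Psi(v),u}=\|v\|^{2-p}\sum_j\psi(\ip{v,g_j})\ip{u,g_j}.
\end{equation}
By Lemma~\ref{lem:bcl}, it is $\gamma$-strongly convex: for $\tau\in[0,1]$,
\begin{equation}\label{eq:convex}
\Psi(\tau v+(1-\tau)u)\le\tau\Psi(v)+(1-\tau)\Psi(u)-\tfrac\gamma2\tau(1-\tau)\|v-u\|^2.
\end{equation}

\begin{lemma}\label{lem:stable}
Suppose $s\le1/300$. Fix any centers $\tilde\mu_0,\dots,\tilde\mu_{m-1}$, and run lines~\ref{ln:gauge}--\ref{ln:balloon} with these centers on two adjacent datasets. Mark the second run with primes. Let $\|\cdot\|$ and $\Psi$ belong to $G_m$, and let $\bar y=n^{-1}\sum_iy_{m,i}$. Then for all $u,v$,
\[
|\ip{\nabla\Psi'(v)-\nabla\Psi(v),u}|\le24s\|v\|\|u\|\qquad\text{and}\qquad\|\bar y'-\bar y\|_*\le9s.
\]
\end{lemma}
\begin{proof}
Let the datasets differ at index $i_0$, and put $s_k=k(2L+1)/n\le s$. We claim that $e^{-s_k}h_k\le h_k'\le e^{s_k}h_k$ for $k\le m$. This is clear for $k=0$. If it holds for $k-1$, then the two gauges agree up to the factor $e^{s_{k-1}}$. So for $i\ne i_0$, the weights $w_{k,i}$ and $w'_{k,i}$ agree up to the factor $e^{s_{k-1}+1/n}$. Since $y'_{k,i_0}\in LK'_{k-1}$ and $h_{k-1}\le2h_k$, equation \eqref{eq:update} gives
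\[
h_k'\le e^{s_{k-1}+1/n}\Big(h_k+\frac Lnh_{k-1}\Big)\le e^{s_{k-1}+1/n}\Big(1+\frac{2L}n\Big)h_k\le e^{s_k}h_k.
\]
The other inequality follows by symmetry.

Let $J$ index the $m$ generators in $G_m$ that come from observation $i_0$. By the preceding argument,
\[
g_j'=c_jg_j\quad\text{with}\quad|\log c_j|\le s\qquad\text{for }j\notin J.
\]
The generator in $J$ from iteration $k$ is $2^{k-m}y_{k,i_0}/n$. It lies in $(2L/n)K_m$, because $K_m\supset2^{k-1-m}K_{k-1}$. Therefore
\begin{equation}\label{eq:exceptional}
\sum_{j\in J}|\ip{v,g_j}|\le s\,h_m(v)\qquad\text{and}\qquad\sum_{j\in J}|\ip{v,g_j'}|\le se^sh_m(v).
\end{equation}
The vector $\bar y$ is the sum of the last $n$ generators. Hence, by \eqref{eq:norms},
\[
|\ip{v,\bar y'-\bar y}|\le(e^s-1+s+se^s)h_m(v)\le9s\|v\|,
\]
which is the second assertion.

For the first, let $\lambda=3s\le1/100$. Both sums in \eqref{eq:exceptional} are at most $\lambda\|v\|$, and $|c_j^p-1|\le2.03\lambda$ for $j\notin J$. Let $P$ be the sum in \eqref{eq:grad}. Applying H\"older's inequality on $J$ and on its complement gives
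\[
|P|\le\|v\|^{p-1}\|u\|,\qquad|P'-P|\le4.03\lambda\|v\|^{p-1}\|u\|,\qquad\big|(\|v\|')^p-\|v\|^p\big|\le3.03\lambda\|v\|^p.
\]
Since $0\le(2-p)/p\le1$, the last bound implies that $(\|v\|'/\|v\|)^{2-p}$ is within $3.03\lambda$ of $1$. By \eqref{eq:grad}, the difference of the gradients is at most $(1.04\cdot4.03+3.03)\lambda\|v\|\|u\|\le24s\|v\|\|u\|$.
\end{proof}

\subsection{Noise that hides its own shape}
\begin{lemma}\label{lem:noise}
Let $\|\cdot\|$ and $\|\cdot\|'$ be norms on $\rdd$ whose half-squares $\Psi$ and $\Psi'$ are continuously differentiable. Let $\bar d\ge d$ and $0<\kappa\le1/2$. Suppose that $\Psi$ satisfies \eqref{eq:convex} with $0<\gamma\le1$, and that
\begin{equation}\label{eq:close}
|\ip{\nabla\Psi'(v)-\nabla\Psi(v),w}|\le\kappa\|v\|\|w\|\qquad\text{for all }v,w.
\end{equation}
Let $\xi$ and $\xi'$ be the associated noises, and let $\|u\|_*\le\kappa\sqrt{\bar d}$. Then
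\[
\D_\alpha(u+\xi'\,|\,\xi)\le18\alpha\kappa^2\bar d/\gamma\qquad\text{for every }\alpha>1.
\]
\end{lemma}
\begin{proof}
Taking $w=v$ in \eqref{eq:close} and using Euler's identity gives $|\Psi'-\Psi|\le\kappa\Psi$. So the two norms agree up to a factor $e^\kappa$, as do their duals. Let $F(z)=\|z\|_*^2/2$ and $F_1(z)=(\|z-u\|_*')^2/2$, and let $N=\int e^{-F}$ and $N_1=\int e^{-F_1}$.

\paragraph{Orders $\alpha\le\gamma/(4\kappa)$:} Give both noises the same scale $S\ge1$, condition on it, and divide by it. This can only shrink $u$, so it suffices to bound the divergence between $e^{-F_1}/N_1$ and $e^{-F}/N$.

The functions $F$ and $F_1$ are the Legendre transforms of $\Psi$ and of $\Psi_1=\Psi'+\ip{u,\cdot}$. Put $\tau=1/\alpha$, so that $\kappa\le\gamma\tau/4$. Fix $x,y\in\rdd$ and let $z=\tau x+(1-\tau)y$. Choose $v_1$ and $v_2$ such that
\[
F_1(z)=\ip{v_1,z}-\Psi_1(v_1)\qquad\text{and}\qquad F(x)=\ip{v_2,x}-\Psi(v_2),
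\]
and put $v_3=\tau v_1+(1-\tau)v_2$. Then
\[
F_1(z)+(1-\tau)F(x)=\ip{v_3,x}+(1-\tau)\ip{v_1,y}-\Psi_1(v_1)-(1-\tau)\Psi(v_2).
\]
The Fenchel--Young inequality gives $\ip{v_3,x}\le F_1(x)+\Psi_1(v_3)$ and $\ip{v_1,y}\le F(y)+\Psi(v_1)$. Writing $\Delta=\Psi_1-\Psi$, we obtain
\begin{equation}\label{eq:fy}
F_1(z)+(1-\tau)F(x)\le F_1(x)+(1-\tau)F(y)+\mathrm{err},
\end{equation}
where
\[
\mathrm{err}=\big[\Delta(v_3)-\Delta(v_1)\big]+\big[\Psi(v_3)-\tau\Psi(v_1)-(1-\tau)\Psi(v_2)\big].
\]

Let $t=\|v_1-v_2\|$. The segment from $v_1$ to $v_3$ has length $(1-\tau)t$, and its points have norm at most $\|v_1\|+t$. Apply \eqref{eq:close} to the first bracket and \eqref{eq:convex} to the second. Then use $\kappa\le\gamma\tau/4$ and maximize over $t$:
\[
\mathrm{err}\le(1-\tau)\Big[\kappa t\big(\|v_1\|+t+\sqrt{\bar d}\big)-\frac{\gamma\tau t^2}2\Big]\le\omega\big(\|v_1\|+\sqrt{\bar d}\big)^2,\qquad\omega:=\frac{(1-\tau)\alpha\kappa^2}\gamma\le\frac1{16}.
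\]
The maximizer $v_1$ satisfies $\|v_1\|'=\|z-u\|_*'$, that is, $\Psi'(v_1)=F_1(z)$. As $\kappa\le1/4$ here, $\|v_1\|^2\le\frac83F_1(z)$. So $\mathrm{err}\le6\omega F_1(z)+2\omega\bar d$, and \eqref{eq:fy} becomes
\[
(1-6\omega)F_1(\tau x+(1-\tau)y)-2\omega\bar d\le\tau\big[\alpha F_1(x)-(\alpha-1)F(x)\big]+(1-\tau)F(y).
\]

Let $I=\int e^{-\alpha F_1+(\alpha-1)F}$. By Lemma~\ref{lem:pl}, and because $F_1$ is homogeneous of degree two about $u$,
\[
I^\tau N^{1-\tau}\le e^{2\omega\bar d}\int e^{-(1-6\omega)F_1}=e^{2\omega\bar d}(1-6\omega)^{-d/2}N_1\le e^{8\omega\bar d}N_1.
\]
The divergence equals $(1-\tau)^{-1}\log(I^\tau N^{1-\tau}/N_1)$, so it is at most $8\alpha\kappa^2\bar d/\gamma$.

\paragraph{Orders $\alpha>\gamma/(4\kappa)$:} The densities of $\xi$ and $u+\xi'$ are $\varphi(\|z\|_*)/N$ and $\varphi(\|z-u\|_*')/N_1$, where
\[
\varphi(t)=\bar d\int_1^\infty x^{-\bar d-d-1}e^{-t^2/(2x^2)}\,dx=\bar d\,t^{-\bar d-d}\int_0^tx^{\bar d+d-1}e^{-x^2/2}\,dx.
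\]
The first formula shows that $\varphi$ decreases and that $e^{t^2/2}\varphi(t)$ increases. The second shows that $t^{\bar d+d}\varphi(t)$ increases. Hence
\[
\Big|\frac{d}{dt}\log\varphi(t)\Big|\le\min(t,2\bar d/t)\le\sqrt{2\bar d}.
\]
Changing the norm therefore changes $\log\varphi$ by at most $2\bar d\kappa$. Shifting by $u$ changes it by at most $\sqrt{2\bar d}\,\|u\|_*\le\sqrt2\,\kappa\bar d$. Also $N/N_1\le e^{\kappa d}$. So $\D_\alpha\le\D_\infty\le4.5\kappa\bar d\le18\alpha\kappa^2\bar d/\gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:privacy}}\label{sec:privacy}
\begin{proof}
Suppose first that the noise is sampled exactly. Since $\sigma\le1/100$, we have $s\le\kappa/4500$ and $\kappa\le1/8$. Fix adjacent datasets and the values $\tilde\mu_0,\dots,\tilde\mu_{m-1}$. The list $G_m$ and the average $\bar y$ are then deterministic functions of the dataset. The noise is multiplied by $\sigma/(5\sqrt{\bar d})=9s/(\kappa\sqrt{\bar d})$.

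After a common translation and rescaling, the two conditional laws of $\tilde\mu_m$ are those of $\xi$ and $u+\xi'$. By Lemma~\ref{lem:stable}, $\|u\|_*\le\kappa\sqrt{\bar d}$ and \eqref{eq:close} holds. Lemma~\ref{lem:noise} bounds the conditional divergence by $18\alpha\kappa^2\bar d/\gamma=\alpha\rho/(4M)$. By composition and post-processing, the exact algorithm is $\rho/4$-zCDP.

We turn to the implementation. The condition on $\sigma$ forces $L\le n$ and $\rho\ge n^{-2}$. On every dataset, \eqref{eq:update} gives
\[
2^{-m}RB\subset K_m\subset(2L)^mR\sqrt d\,B.
\]
The unit ball of $\|\cdot\|_*$ lies between $K_m/e$ and $K_m$, and both this ball and $K_m$ have explicit support functions. The ellipsoid method \citep{GLS88} therefore computes the numbers $t_i$, and gives a weak membership oracle for this ball, in polynomial time. The vector $W$ has the law of a uniform point of the ball multiplied by an independent $\chi_{d+2}$ variable. By Lemma~\ref{lem:sampling}, we can draw each $\xi_m$ within total variation distance $\rho\delta/(100M|\Gamma|)$ in polynomial time, since $\log|\Gamma|\lesssim d\log(nR)$.

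It remains to absorb the sampling error. Passing from total variation error to pointwise error by smoothing is a familiar step; compare \citet{MV22}. Let $P$ and $\hat P$ be the exact and the implemented output laws on $\Gamma$. They differ by at most $\rho\delta/(100|\Gamma|)$ at each point, while $P\ge\delta/(4|\Gamma|)$. So $|\log(\hat P/P)|\le\rho/12$. For adjacent datasets and $\alpha\ge2$,
\[
\D_\alpha(\hat P'|\hat P)\le\frac{\alpha\rho}4+\frac{2\alpha-1}{\alpha-1}\cdot\frac\rho{12}\le\frac{(\alpha+1)\rho}4\le\alpha\rho.
\]
For $\alpha<2$, the divergence is at most $\D_2(\hat P'|\hat P)\le3\rho/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}
\begin{proof}
Use the parameters \eqref{eq:params} with $(d+1,3R^2)$ in place of $(d,R)$. Take $L=4r_0$, where $r_0=C_1\sqrt{d+\log(n/\delta)}$ for a large constant $C_1$. Run lines~\ref{ln:gauge}--\ref{ln:balloon} of Algorithm~\ref{alg:main} for $M$ iterations on the data points in $\re^{d+1}$, keeping every center at $0$. Let $\|\cdot\|$ be the norm of $G_M$, and put $q=\gamma\rho/(20000s^2)$. Draw $\hat\beta\in\rdd$ with density proportional to
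\[
\|(\hat\beta,-1)\|^{-q},
\]
and obtain $\tilde\beta$ from it by the last two lines of Algorithm~\ref{alg:main}. If $q<4(d+1)$, output $0$ instead. The hypothesis $\varepsilon\le1$ rules out this case, and $q\ge4(d+1)$ implies $s\le1/300$.

\paragraph{Privacy and time:} Lemma~\ref{lem:stable} gives \eqref{eq:close} with the constant $\kappa_0=24s$. For $\alpha>\gamma/(4\kappa_0)$, the norms agree up to $e^{\kappa_0}$, so $\D_\alpha\le\D_\infty\le2\kappa_0q\le8\alpha\kappa_0^2q/\gamma$.

For smaller $\alpha$, consider $w$ in the half-space $\{w_{d+1}<0\}$ with density proportional to $e^{-V}$, where
\[
V(w)=\Psi(w)-(q-d-1)\log|w_{d+1}|.
\]
Substituting $w=t(\hat\beta,-1)$ and integrating over $t>0$ shows that $\hat\beta$ can be obtained as a function of $w$. The function $V$ is $\gamma$-strongly convex, and $V'-V=\Delta:=\Psi'-\Psi$. Let $\tau=1/\alpha$, $\omega=(1-\tau)\alpha\kappa_0^2/\gamma\le1/16$, $z=\tau x+(1-\tau)y$ and $t=\|x-y\|$. Then
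\begin{align*}
V'(z)-\tau[\alpha V'(x)-(\alpha-1)V(x)]-(1-\tau)V(y)&\le\Delta(z)-\Delta(x)-\tfrac\gamma2\tau(1-\tau)t^2\\
&\le(1-\tau)\big[\kappa_0t(\|z\|+t)-\tfrac\gamma2\tau t^2\big]\\
&\le\omega\|z\|^2\le3\omega\Psi'(z).
\end{align*}
By homogeneity, $\int e^{-V'+3\omega\Psi'}=(1-3\omega)^{-q/2}\int e^{-V'}$. As in Lemma~\ref{lem:noise}, Lemma~\ref{lem:pl} now gives $\D_\alpha\le3\alpha\kappa_0^2q/\gamma$. By the choice of $q$, the exact algorithm is $\rho/4$-zCDP.

For the implementation, recall that $\|\cdot\|$ is within a factor $\exp(O(M\log(nR)))$ of the Euclidean norm. So for a polynomially large $T$, the convex set $\{\|w\|^2\le T,\ w_{d+1}\le-e^{-T}\}$ carries all but an exponentially small part of the mass of $w$. On this set, $V$ varies by a polynomial amount. We apply Lemma~\ref{lem:sampling} there and absorb the error as in Section~\ref{sec:privacy}.

\paragraph{Accuracy:} Change coordinates by $(x,y)\mapsto(\Sigma^{-1/2}x,(y-\ip{\beta,x})/\varsigma)$. The uncorrupted points become standard Gaussian vectors $Z_i=(Y_i,\zeta_i)$, and $B\subset K_0\subset9R^3\sqrt{d+1}\,B$. The vector $u=\Sigma^{1/2}(\hat\beta-\beta)/\varsigma$ has density proportional to $\|(u,-1)\|^{-q}$.

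The hypothesis $\varepsilon\le1$ gives $\eta L\le1/100$, $r_0\le n$, and $n,q\ge C(d\log(q/\gamma)+\ell)$. Note that $r_0^{\gamma}\le e$. By standard Gaussian concentration, with probability at least $1-\delta/4$,
\[
\max_i|Z_i|\le r_0,\qquad\frac12\le\frac1n\sum_i|\ip{v,Z_i}|\le1\ \text{ for all unit }v,\qquad\Big|\sum_i\psi(\zeta_i)Y_i\Big|\lesssim\sqrt{n\bar d}.
\]
For the last bound, condition on the $\zeta_i$ and use $|\psi(\zeta_i)|\le e$.

If $K_{m-1}\supset B/2$, then no uncorrupted point is clipped in iteration $m$, and $h_m(v)\ge(1/4+1/2-\eta r_0)|v|\ge|v|/2$. So $K_m\supset B/2$ for all $m$. Also $h_m(v)\le(1/2+\eta L)h_{m-1}(v)+|v|$, which gives
\[
h_m(v)\le(2/3)^mh_0(v)+3|v|,\qquad\text{with}\qquad(2/3)^Mh_0(v)\le|v|/n.
\]
Thus $\|\cdot\|$ is within a constant factor of the Euclidean norm.

The list $G_M$ contains the vectors $2^{m-M}Z_i/n$ for all $m$ and all uncorrupted $i$. The remaining generators contribute to $h_M(v)$ at most
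\[
2^{-M}h_0(v)+\eta L\sum_m2^{m-M}h_{m-1}(v)\lesssim(\eta L+1/n)|v|.
\]
Let $v_0=(0,-1)$ and $\chi=\sqrt{\bar d/n}+\eta L$. In \eqref{eq:grad} at $v_0$, the uncorrupted generators give a multiple, of size at most $2/n$, of the sum of $\psi(\zeta_i)\ip{u,Y_i}$ over uncorrupted $i$. This sum differs from the full sum by at most $e\eta nr_0|u|$. Hence $|\ip{\nabla\Psi(v_0),(u,0)}|\lesssim\chi|u|$ for all $u$. Strong convexity then gives
\[
\|(u,-1)\|^2\ge\|v_0\|^2(1+c\gamma|u|^2)\qquad\text{whenever }|u|\ge C\chi/\gamma.
\]
On the other hand, $\|(u,-1)\|^{-q}\ge c\|v_0\|^{-q}$ when $|u|\le1/q$. Since $q\ge4d$, it follows that for $t\ge C\chi/\gamma$,
\[
\Pr(|u|>t)\le\frac{Cq^d}{\operatorname{vol}(B)}(1+c\gamma t^2)^{-q/4}\int_{\rdd}(1+c\gamma|u|^2)^{-d}\,du\le(Cq/\gamma)^d(1+c\gamma t^2)^{-q/4},
\]
where $B$ now denotes the unit ball of $\rdd$. So, except with probability $e^{-\ell}$,
\[
|u|\lesssim\frac\chi\gamma+\sqrt{\frac{d\log(q/\gamma)+\ell}{\gamma q}}.
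\]
Substituting $q$, $s$ and $L$ shows that $|u|\le\varepsilon/2$ if the exponent $C$ in the theorem is large enough. In particular $|\hat\beta|\le2R$, so rounding adds at most $1/n$ to the error. The uniform output and the sampling error are counted as in Theorem~\ref{thm:main}.
\end{proof}

\section{Useful existing results}
\begin{lemma}[Pr\'ekopa--Leindler; see \citealp{Gar02}]\label{lem:pl}
Let $0<\tau<1$, and let $f_0,f_1,f_2$ be nonnegative measurable functions on $\rdd$. If $f_0(\tau x+(1-\tau)y)\ge f_1(x)^\tau f_2(y)^{1-\tau}$ for all $x,y$, then $\int f_0\ge(\int f_1)^\tau(\int f_2)^{1-\tau}$.
\end{lemma}

\begin{lemma}[\citealp{BCL94}]\label{lem:bcl}
For $1<p\le2$, the function $\|\cdot\|_{\ell_p}^2/2$ is $(p-1)$-strongly convex with respect to $\|\cdot\|_{\ell_p}$, in every dimension.
\end{lemma}

\begin{lemma}[Talagrand's inequality; see \citealp{BLM13}, Chapter 12]\label{lem:talagrand}
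Let $Z_1,\dots,Z_n$ be independent and identically distributed. Let $\mathcal F$ be a separable class of functions with $|g|\le T$ and $\E g(Z_1)^2\le1$ for all $g\in\mathcal F$. Put $\mathcal S=\sup_{g\in\mathcal F}|n^{-1}\sum_ig(Z_i)-\E g(Z_1)|$. Then $\mathcal S\lesssim\E\mathcal S+\sqrt{\ell/n}+T\ell/n$ with probability at least $1-e^{-\ell}$.
\end{lemma}

\begin{lemma}[\citealp{LV07}; see \citealp{HKMN23} for approximate oracles]\label{lem:sampling}
Let $K\subset\rdd$ be a convex body, given by a weak membership oracle, that lies between known concentric balls of radii $r_1<r_2$. Let $V$ be a convex function on $K$, given by an evaluation oracle, with $\sup V-\inf V\le T$. One can sample within total variation distance $\delta'$ of the density proportional to $e^{-V}$ on $K$ in time polynomial in $d$, $T$, $\log(r_2/r_1)$ and $\log(1/\delta')$.
\end{lemma}

\end{document}
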